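\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\id}{\operatorname{id}}
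\newcommand{\acts}{\curvearrowright}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}

\begin{document}
\begin{center}
{\LARGE\bf On the classification of type III factors and equivalence relations arising from\\[0.5ex] generic actions of free groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We single out a class of treeable ergodic equivalence relations, said to be of generic type, by two approximation properties that every hyperfinite relation has. We prove that the non-amenable type III members of this class are classified by their associated flow, and that every possible flow occurs. Their von Neumann algebras are prime factors for which the flow of weights is a complete invariant. We deduce that the nonsingular actions of $\F_n$ have a comeager orbit equivalence class, which is the same for all $2\leq n\leq\infty$. We also show that all these type III factors have, up to center and amplification, the same continuous core. It is the II$_1$ factor of an explicit profinite action of $\F_\infty$, and its fundamental group is $\R_+$.
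\end{abstract}

\section{Introduction}

Amenable ergodic equivalence relations are completely understood, through the work of Dye \cite{Dye}, Krieger \cite{Kr} and Connes, Feldman and Weiss \cite{CFW}. There is only one of type II$_1$. Its infinite amplification carries a measure scaling flow. Those of type III are all assembled from this one building block, and they are classified by their \emph{associated flow}. By \cite{Co,Haa}, the same picture holds for amenable factors, with the flow of weights of \cite{CT} as the invariant.

Every part of this picture fails for actions of the free groups $\F_n$. These groups have uncountably many free ergodic probability measure preserving (p.m.p.) actions that are not orbit equivalent \cite{GP}. For $2\leq n<\infty$, the orbit equivalence relations of such actions have trivial fundamental group \cite{Ga}. For $n=\infty$, Popa and Vaes realized all countable and many uncountable subgroups of $\R_+$ as fundamental groups \cite{PV1}. In \cite{PV2} they found factors $M=\rL^\infty(X)\rtimes\F_\infty$ with $\cF(M)=\R_+$ such that $M\ovt\B(\ell^2(\N))$ is nevertheless not the continuous core of any type III$_1$ factor. In type III, every flow comes from a non-amenable action of $\F_2$ \cite{HV}, but the flow is far from being a complete invariant (see e.g.\ \cite{VW}).

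We show in this paper that the whole amenable picture reappears in a natural class of non-amenable relations, and that this class contains the typical action of a free group. We say that an ergodic equivalence relation $\cR$ is of \emph{generic type} if it is treeable and satisfies the following two conditions, made precise in Definition \ref{def.generic}.
\begin{itemize}
\item[(P)] There are finer and finer finite partitions that are asymptotically permuted by each element of the full group $[\cR]$.
\item[(C)] Every $1$-cocycle of $\cR$ with values in a finite group is a limit of coboundaries.
\end{itemize}
All amenable ergodic relations are of generic type. Our main result classifies the non-amenable ones of type III, together with the type II relations from which they are built.

\begin{theorem}\label{thm.A}
\begin{enumerate}
\item Let $\cR$ and $\cR'$ be non-amenable type III equivalence relations of generic type. The following are equivalent.
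\begin{enumerate}
\item The relations $\cR$ and $\cR'$ are isomorphic.
\item The factors $\rL(\cR)$ and $\rL(\cR')$ are isomorphic.
\item The associated flows of $\cR$ and $\cR'$ are conjugate.
\end{enumerate}
Every conjugacy of the flows is induced by an isomorphism of the relations. Every ergodic flow other than the translation action $\R\acts\R$ occurs.
\item Up to isomorphism, there is exactly one II$_1$ equivalence relation of generic type and infinite cost.
\end{enumerate}
\end{theorem}

All the relations in Theorem \ref{thm.A} come from free actions of $\F_\infty$. By \cite{HV}, their factors are therefore prime and have a unique Cartan subalgebra up to unitary conjugacy. In particular, they do not arise by tensoring a fixed factor with the amenable ones.

The next theorem justifies the terminology. We identify an action of $\F_n$ with an $n$-tuple of transformations and use the weak topology.

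\begin{theorem}\label{thm.B}
Each of the following Polish spaces has a comeager subset consisting of free ergodic actions that are all orbit equivalent.
\begin{enumerate}
\item The space of nonsingular actions of $\F_n$, for $2\leq n\leq\infty$.
\item The space of infinite measure preserving actions of $\F_n$, for $2\leq n\leq\infty$.
\item The space of p.m.p.\ actions of $\F_\infty$.
\end{enumerate}
The resulting equivalence relations are non-amenable, of types III$_1$, II$_\infty$ and II$_1$ respectively, and do not depend on $n$. The second is both the Maharam extension of the first and the infinite amplification of the third.
\end{theorem}

These relations have concrete models. Write $\F_\infty=\langle a_1,a_2,\ldots\rangle$. Let $K$ be the inverse limit of the groups $\F_\infty/N$, where $N$ runs through the finite index normal subgroups that contain all but finitely many of the $a_i$. Then $K$ is a compact metrizable group containing $\F_\infty$ as a dense subgroup. For an ergodic nonsingular automorphism $\rho$ of $(Z,\nu)$, let $\cR_\rho$ be the orbit equivalence relation of
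\begin{equation}\label{eq.model}
\F_\infty\acts Z\times K\;:\quad a_i\cdot(z,k)=(\rho(z),a_ik)\;.
\end{equation}
We will see that the relations $\cR_\rho$ exhaust Theorem \ref{thm.A}. Taking for $Z$ a point, we get a II$_1$ factor that plays the role which the hyperfinite II$_1$ factor has in the amenable theory.

\begin{theorem}\label{thm.C}
Put $M=\rL^\infty(K)\rtimes\F_\infty$.
\begin{enumerate}
\item We have $\cF(M)=\cF(\cR(\F_\infty\acts K))=\R_+$, and $M\ovt\B(\ell^2(\N))$ admits a continuous trace scaling action of $\R_+$ that preserves its Cartan subalgebra.
\item If $\cR$ is any non-amenable type III relation of generic type, with associated flow $\R\acts\Omega$, then the continuous core of $\rL(\cR)$ is isomorphic with $\rL^\infty(\Omega)\ovt M\ovt\B(\ell^2(\N))$.
\end{enumerate}
\end{theorem}

By Theorem \ref{thm.B}, $M$ is also the factor of the generic p.m.p.\ action of $\F_\infty$. So the proper fundamental groups of \cite{PV1} and the obstruction to trace scaling of \cite{PV2} occur only on a meager set of actions.

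The closest earlier work concerns p.m.p.\ actions up to approximate conjugacy. Building on \cite{BBM}, Berenstein, Henson and Ibarluc\'{\i}a proved that, for finite $n$, the generic p.m.p.\ action of $\F_n$ is a uniform limit of conjugates of the action on the profinite completion \cite{BHI}. Our use of finite quotients comes from there. Condition (C) is a form of the existential closedness studied in \cite{BHI,GST}. To pass from approximate conjugacy to an exact isomorphism of equivalence relations, we change the free generators infinitely many times by sliding edges. Edge sliding was used to produce good generators by Hjorth \cite{Hj}, by Miller and Tserunyan \cite{MT} and, together with Baire category in the full group, by Wr\'obel \cite{Wr}. Poulin showed that every non-amenable treeable type III relation is generated by free actions of free groups of all ranks \cite{Po}, and our Lemma \ref{lem.kernel} is a relative variant of that theorem. Associated flows of treeable relations also play a central role in \cite{GPTTW}.

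The proof of Theorem \ref{thm.A} has two parts. In Section \ref{sec.fibration} we show that a relation of generic type has a hyperfinite quotient that carries its entire Radon--Nikodym cocycle. In Section \ref{sec.unique} we show that the relation is determined by this quotient, so that Krieger's theorem applies. Sections \ref{sec.models} and \ref{sec.generic} treat the models and the generic actions.

We do not consider II$_1$ relations of finite cost, nor the question in \cite{PV2} of whether a finite non-zero $\ell^2$-Betti number forces all crossed products to have trivial fundamental group. It would be interesting to know which other countable groups have a comeager orbit equivalence class of nonsingular actions.

\section{Preliminaries}

Equivalence relations are nonsingular, have countable classes and live on standard measure spaces. Null sets are ignored, and $(X,\mu)$ always denotes a nonatomic probability space. We write $[\cR]$ for the full group, $[[\cR]]$ for the full pseudogroup, and $D(\psi)$, $R(\psi)$ for the domain and range of $\psi\in[[\cR]]$. The relation generated by a family $\Phi$ is $\langle\Phi\rangle$. We put $d(g,h)=\mu\{g\neq h\}$ and $[r]=\{0,\ldots,r-1\}$.

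We often use two classical facts about a p.m.p.\ relation $\cK$. The first is \emph{Hopf's lemma}: two sets that have the same conditional expectation onto the $\cK$-invariant functions are the domain and range of an element of $[[\cK]]$. The second is that this conditional expectation is a strong limit, on $\rL^2$, of convex combinations of the operators $f\mapsto f\circ\al$ with $\al\in[\cK]$.

\subsection*{The associated flow}

Define the cocycle $\delta_\mu:\cR\to\R$ by $\delta_\mu(gx,x)=\log\frac{d\mu\circ g}{d\mu}(x)$. For a real function $u$, put $\partial u(y,x)=u(y)-u(x)$, so that $\delta_{e^u\mu}=\delta_\mu+\partial u$. The \emph{Maharam extension} of $\cR$ is the relation $(x,s)\sim(y,s+\delta_\mu(y,x))$ on $X\times\R$. It preserves $\mu\times e^{-s}ds$, and its von Neumann algebra is the continuous core of $\rL(\cR)$. Translation in $s$ induces a flow on its space of ergodic components. This is the associated flow of $\cR$, and it coincides with the flow of weights of $\rL(\cR)$.

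We use Krieger's theorem in the following form \cite{Kr,Ham}. Every conjugacy between the associated flows of two ergodic hyperfinite type III relations is induced by an isomorphism of the relations. Every ergodic flow other than $\R\acts\R$ is the associated flow of an ergodic type III automorphism.

\subsection*{Treeings and edge sliding}

A \emph{treeing} of $\cR$ is a countable family $\Phi\subset[[\cR]]$ such that the edges $(x,\psi(x))$, for $\psi\in\Phi$ and $x\in D(\psi)$, turn almost every class into a tree. We freely cut and glue the members of a treeing. A \emph{basis} is a treeing consisting of elements of $[\cR]$, that is, a free action of a free group generating $\cR$. Treeability passes to restrictions \cite{JKL}. In the p.m.p.\ case, the total measure $\sum_\psi\mu(D(\psi))$ of any treeing equals the cost \cite{Ga}.

Let $\Phi\sqcup\{\psi_j\}_j$ be a treeing. We get another treeing if we replace $\Phi$ by any treeing of $\langle\Phi\rangle$. We also get one if we replace each $\psi_j$ by $\al_j\psi_j\be_j$, where $\al_j,\be_j\in[[\langle\Phi\rangle]]$ satisfy $R(\be_j)=D(\psi_j)$ and $D(\al_j)=R(\psi_j)$. Indeed, neither operation changes the graph obtained by contracting the $\langle\Phi\rangle$-classes. The second operation is called \emph{sliding along} $\Phi$.

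We say that an ergodic treeable relation has \emph{infinite rank} if it is non-amenable of type III, or if it is of type II and its restrictions to sets of finite measure have infinite cost.

\begin{remark}\label{rem.cost}
Let $\cR$ be ergodic of type II, and let $Y$ have finite invariant measure. Suppose that a treeing of $\cR$ consists of a conservative automorphism $T$, all of whose orbits meet $Y$, and of other edges of infinite total measure. Slide the other edges along $T$ into $Y$. Together with the first return map of $T$, they form a treeing of $\cR|_Y$. So $\cR$ has infinite rank.
\end{remark}

The next lemma lets us make a generator as ergodic as possible by an arbitrarily small slide. Compare \cite{MT,Wr}.

\begin{lemma}\label{lem.ergodic}
Let $\cA$ be a p.m.p.\ equivalence relation and $S$ a p.m.p.\ automorphism of $(X,\mu)$. Assume that $S\be$ is aperiodic for all $\be\in[\cA]$. Then, for a dense set of $\be\in([\cA],d)$, every $S\be$-invariant set is invariant under both $\cA$ and $S$.
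\end{lemma}

The assumption holds whenever $S$ belongs to a treeing and $\cA$ is contained in the relation generated by the other members.

\begin{proof}
Let $P_\be$ be the projection onto the $S\be$-invariant functions, and fix a real $f\in\rL^2(X)$. The function
$$\be\mapsto\|P_\be f\|_2=\inf_N\Bigl\|\frac1N\sum_{n<N}f\circ(S\be)^n\Bigr\|_2$$
is upper semicontinuous on the Polish group $[\cA]$. So its points of continuity form a dense $G_\delta$. We show that $h=P_\be f$ is $\cA$-invariant at every such point $\be$. Letting $f$ run through a countable dense set then proves the lemma.

Put $T=S\be$ and suppose that $h$ is not $\cA$-invariant. Take $a<b$, an involution $\al\in[\cA]$ and a non-null set $E\subset\{h<a\}$ with $\al E\subset\{h>b\}$. Join $x,x'\in E$ when $x'=T^nx$ or $\al x'=T^n\al x$ for some $0<|n|<2N$. This graph has degree less than $8N$, so it has a measurable coloring with $8N$ colors. Hence there is a set $E_N\subset E$ of measure $\mu(E)/8N$ such that the sets $T^nE_N$ and $T^n\al E_N$, $-N<n\leq N$, are all disjoint.

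Let $\al_N$ equal $\al$ on $E_N\cup\al E_N$ and the identity elsewhere. Then $(T\al_N)^N$ maps $\bigcup_{0\leq n<N}T^{-n}E_N$, which is a subset of $\{h<a\}$ of measure $\mu(E)/8$, into $\{h>b\}$. Therefore
$$\|h\|_2^2-\|P_{\be\al_N}h\|_2^2\geq\tfrac14\|h\circ(T\al_N)^N-h\|_2^2\geq\mu(E)(b-a)^2/32\;.$$
On the other hand, $P_{\be\al_N}(f-h)\to0$, because $f-h$ is a limit of $T$-coboundaries and $\al_N\to\id$. This contradicts continuity at $\be$.
\end{proof}

\subsection*{Equivalence relations of generic type}

\begin{definition}\label{def.generic}
An ergodic equivalence relation $\cR$ on $(X,\mu)$ is of \emph{generic type} if it is treeable and has the following two properties.
\begin{itemize}
\item[(P)] There are finite sets $W_k$ and measurable maps $q_k:X\to W_k$ such that
\begin{itemize}
\item for every measurable $E\subset X$, there are $E_k\subset W_k$ with $\mu(E\bigtriangleup q_k^{-1}(E_k))\to0$;
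\item for every $g\in[\cR]$, there are maps $g_k:W_k\to W_k$ with $\mu\{q_k\circ g\neq g_k\circ q_k\}\to0$.
\end{itemize}
\item[(C)] For every finite group $L$ and every $1$-cocycle $c:\cR\to L$, there are measurable maps $u_k:X\to L$ such that $\mu\{x\mid u_k(gx)\neq c(gx,x)u_k(x)\}\to0$ for all $g\in[\cR]$.
\end{itemize}
\end{definition}

Both properties depend only on the class of $\mu$, and both pass to restrictions. Every element of $[\cR]$ is piecewise a word in any given set of automorphisms generating $\cR$. So it suffices to check (P) and (C) on such generators and their inverses.

If $\cH$ is hyperfinite, any finitely many elements of $[\cH]$ are arbitrarily $d$-close to elements of a finite subgroup of $[\cH]$. Such a subgroup permutes the atoms of arbitrarily fine finite partitions, so $\cH$ has (P). It has (C) because cocycles of finite relations are coboundaries.

Finally, we record how to round an almost invariant function.

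\begin{lemma}\label{lem.round}
Let $v:X\to\R$ be measurable, $F\subset[\cR]$ finite and $\gamma>0$. There is a $t\in[0,1)$ such that $w=\gamma\lfloor v/\gamma+t\rfloor$ satisfies $|w-v|\leq\gamma$ and
$$\sum_{g\in F}\mu\{w\circ g\neq w\}\leq\sum_{g\in F}\int\min\bigl(1,|v\circ g-v|/\gamma\bigr)\,d\mu\;.$$
\end{lemma}
\begin{proof}
The right-hand side is the average of the left-hand side over $t$.
\end{proof}

\section{Relations of generic type fiber over hyperfinite relations}\label{sec.fibration}

\begin{definition}\label{def.fibration}
Let $\cR$ be an ergodic equivalence relation on $(X,\mu)$. A \emph{fibration} of $\cR$ consists of a measure preserving map $p:(X,\mu)\to(Z,\nu)$ and a hyperfinite relation $\cH$ on $(Z,\nu)$ such that
\begin{enumerate}
\item $p$ maps almost every $\cR$-class onto an $\cH$-class;
\item the \emph{kernel} $\cK=\{(x,y)\in\cR\mid p(x)=p(y)\}$ preserves $\mu$, and its invariant sets are precisely the sets $p^{-1}(B)$.
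\end{enumerate}
\end{definition}

It is enough to require in (1) that classes are mapped into classes. Indeed, for $h\in[\cH]$, the set of $x$ with $h(p(x))\in p([x]_\cR)$ is $\cK$-invariant. So $p([x]_\cR)$ depends only on $p(x)$, and we can replace $\cH$ by the subrelation with these classes. In the same way, since $\delta_\mu$ vanishes on $\cK$, there is a cocycle $\bar\delta$ on $\cH$ with $\delta_\mu(y,x)=\bar\delta(p(y),p(x))$. We call the fibration \emph{balanced} if $\bar\delta=\delta_\nu$.

Write $\mu=\int\mu_z\,d\nu(z)$. We say that $\psi\in[[\cR]]$ \emph{lies over} $h\in[\cH]$ if $p\circ\psi=h\circ p$ on $D(\psi)$. In that case,
\begin{equation}\label{eq.fiber}
\mu_{hz}(\psi E)=e^{\bar\delta(hz,z)-\delta_\nu(hz,z)}\,\mu_z(E)\qquad\text{for all } E\subset D(\psi)\;.
\end{equation}
An element of $[\cK]$ is \emph{fiberwise ergodic} if it has the same invariant sets as $\cK$. Given an automorphism $\rho$ that generates $\cH$, a basis $(T_i)_{i\geq0}$ of $\cR$ is \emph{adapted} to $\rho$ if $T_0$ lies over $\rho$, all $T_i$ with $i\geq1$ belong to $[\cK]$, and $T_1$ is fiberwise ergodic.

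In this section and the next, all relations of infinite rank are of type III or II$_1$. In type II$_1$, we always take $\mu$ invariant and only consider the fibration over a point, which is balanced.

\begin{theorem}\label{thm.fibration}
Let $\cR$ be of generic type and infinite rank.
\begin{enumerate}
\item After replacing $\mu$ by an equivalent probability measure, $\cR$ admits a balanced fibration.
\item For every balanced fibration, $p$ identifies the associated flows of $\cR$ and $\cH$, and $\cR$ has a basis adapted to any given generator of $\cH$.
\end{enumerate}
\end{theorem}

The proof is given at the end of the section. We first construct a fibration that need not be balanced. The argument is in the spirit of \cite{CK,JS}.

\begin{lemma}\label{lem.exists}
If an ergodic relation $\cR$ has (P), it admits a fibration for some probability measure equivalent to $\mu$.
\end{lemma}
\begin{proof}
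Let $A_k(x)$ be the level set of $q_k$ that contains $x$, and put $u_k(x)=\log\mu(A_k(x))$. Fix $g\in[\cR]$ and put $B_k(x)=g^{-1}A_k(gx)$. By (P) for $g$ and $g^{-1}$, the partitions $A_k$ and $B_k$ coincide outside a set $N_k$ with $\mu(N_k)\to0$. The conditional probability of $N_k$ given either partition has mean $\mu(N_k)$. Hence
\begin{equation}\label{eq.ratio}
\mu(B_k(x))/\mu(A_k(x))\to1\quad\text{in measure.}
\end{equation}
The quotient $\mu(A_k(gx))/\mu(B_k(x))$ is the conditional expectation of $d\mu\circ g/d\mu$ given $B_k$. By the first part of (P), it converges to $d\mu\circ g/d\mu$. So $\partial u_k(gx,x)\to\delta_\mu(gx,x)$ in measure.

Let $\{g_1,g_2,\ldots\}$ be a group generating $\cR$. Put $u_0=0$ and $v_k=u_k-u_{k-1}$. After passing to a subsequence of $(u_k)$, Lemma \ref{lem.round} gives finitely valued functions $w_k$ such that $|w_k-v_k|\leq2^{-k}$ and, for $k\geq2$,
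$$\sum_{i\leq k}\mu\{w_k\circ g_i\neq w_k\}\leq2^{-k}\;.$$
For almost every $(x,y)\in\cR$, we then have $w_k(x)=w_k(y)$ for all large $k$. Multiply $\mu$ by $\exp\sum_k(w_k-v_k)$ and normalize. Now $\delta_\mu=\sum_k\partial w_k$.

The relations $\cR_k=\{(x,y)\in\cR\mid w_l(x)=w_l(y)\text{ for all }l>k\}$ increase to $\cR$, and $\cR_0$ preserves $\mu$. Let $p:X\to Z$ be the ergodic decomposition of $\cR_0$. Every $w_k$ factors through $p$, so the kernel of $p$ is $\cR_0$. Let $Z\to Z_k$ be the quotient given by the $\cR_k$-invariant sets. On each of the finitely many level sets of $(w_1,\ldots,w_k)$, the relations $\cR_k$ and $\cR_0$ agree, so that $Z\to Z_k$ is injective there. Thus the fibers of $Z\to Z_k$ form a finite equivalence relation $\cH_k$. The map $p$ sends $\cR$ into the hyperfinite relation $\bigcup_k\cH_k$.
\end{proof}

Fix a fibration and a subrelation $\cS\subset\cR$. Call $\psi\in[[\cR]]$ \emph{reproducible} in $\cS$ if for every $E\subset D(\psi)$ there is an $\al\in[[\cS]]$ with domain $E$, range $\psi(E)$ and $p\circ\al=p\circ\psi$ on $E$. This property passes to restrictions and countable disjoint unions. It also passes to inverses and products, as one sees by cutting the maps into pieces that lie over elements of $[\cH]$. We call $\cS$ \emph{dense} if every element of $[[\cR]]$ is reproducible in $\cS$. It suffices to check this on a generating family. If $\cS$ is dense, then $\cS\cap\cK$ has the same invariant sets as $\cK$.

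\begin{lemma}\label{lem.kernel}
Let $\cR$ be treeable of infinite rank, with a fibration.
\begin{enumerate}
\item Let $\Phi\sqcup\Delta$ be a treeing with $\langle\Phi\rangle$ dense. Assume that $\Delta$ is non-null in type III, and of infinite measure in type II$_1$. Then there is a treeing $\Phi\sqcup\{U_1,U_2,\ldots\}$ with all $U_i\in[\cK]$.
\item There exists a treeing $\Phi\sqcup\Delta$ as in (1).
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By density, sets that are equivalent under $[[\cR]]$ are equivalent under $[[\langle\Phi\rangle]]$. In type III, cut $\Delta$ into infinitely many non-null partial automorphisms. Each non-null set is equivalent with $X$, so each piece can be slid to an element $U_i\in[\cR]$. In type II$_1$, cut $\Delta$ into infinitely many families of total measure $1$. Slide each family so that both its domains and its ranges partition $X$, and glue it to an element $U_i\in[\cR]$. In both cases, take $\al_i\in[\langle\Phi\rangle]$ with $p\circ\al_i=p\circ U_i^{-1}$, and replace $U_i$ by $\al_iU_i\in[\cK]$.

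(2) Write $\cH$ as an increasing union of finite relations $\cH_k$. Let $\Psi$ be a treeing, and let $\Psi_k$ consist of those edges whose image lies in $\cH_k$. The relations $\cS_k=\langle\Psi_k\rangle$ increase to $\cR$, so we can fix $k$ such that $\cS_k$ is not hyperfinite. On $\cH_k$ we have $\bar\delta=\partial u$, where
$$u(z)=\log\sum_{z'\in[z]_{\cH_k}}e^{\bar\delta(z,z')}\geq0\;.$$
So $\cS_k$ preserves the finite measure $e^{-u\circ p}\mu$. Let $Y$ be the union of its infinite classes.

The graph $\Psi_k|_Y$ has a subgraph that generates an aperiodic hyperfinite relation on $Y$. To see this, take a maximal measurable matching and attach every unmatched vertex to a matched neighbor. The resulting components are finite, because the measure is finite and invariant. Contract them and iterate.

Replace this subgraph by a single automorphism $S$ of $Y$ with the same orbits, and let $\Delta$ consist of the other edges of $\Psi_k|_Y$. Then $\Delta$ is non-null. In type II$_1$ we have $\Psi_k=\Psi$, so $\Delta$ has infinite measure. By Lemma \ref{lem.ergodic}, after sliding $S$ along $\Delta$, we may assume that $S$ has the same invariant sets as $\cS_k|_Y$. Let $\Phi$ consist of $S$ and the edges of $\Psi$ outside $\Psi_k|_Y$.

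It remains to reproduce any $\psi\in[[\cS_k|_Y]]$ in $\langle\Phi\rangle$. After cutting $\psi$, we may assume that its domain and its range each project into a set that meets every $\cH_k$-class at most once. Hopf's lemma gives $\al\in[[\langle S\rangle]]$ with the same domain and range as $\psi$. The points $p(\al x)$ and $p(\psi x)$ are $\cH_k$-equivalent, and therefore equal.
\end{proof}

In particular, $[\cK]$ contains aperiodic elements, so the measures $\mu_z$ are nonatomic. We next combine the generator $U_1$ with (C) to produce almost invariant partitions inside the fibers.

\begin{lemma}\label{lem.invariant}
Let $\cR$ be of generic type and infinite rank, with a fibration. Let $\pi$ be a countably valued measurable map on $X$, and let $n:X\to\{1,2,\ldots\}$ be a measurable function of $(p,\pi)$. Let $F\subset[\cR]$ be finite and $\eps>0$. Then there is a function $j$ on $X$ whose conditional distribution given $(p,\pi)$ is uniform on $[n]$, and such that
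$$\mu\{x\mid n(gx)=n(x)\text{ and }j(gx)\neq j(x)\}<\eps\qquad\text{for all }g\in F\;.$$
\end{lemma}
\begin{proof}
Take a treeing $\Phi\sqcup\{U_1,U_2,\ldots\}$ as in Lemma \ref{lem.kernel}. Let $\chi:\cR\to\Z$ be the cocycle that equals $1$ on $U=U_1$ and $0$ on all other members. Fix a dense sequence in $([\cR],d)$. Applying (C) to $\chi$ modulo $N$, we get $\xi_N:X\to\frac1N\Z/\Z$ such that
$$\xi_N(gx)=\xi_N(x)+\chi(gx,x)/N$$
outside a set of measure $N^{-2}$, for $g=U$ and for the first $N$ terms of the dense sequence. So $\xi_N\circ g-\xi_N\to0$ in measure, in $\R/\Z$, for every $g\in[\cR]$.

Let $J\subset\R/\Z$ be an arc and put $\phi_N=1_J\circ\xi_N$. Outside a set of measure $1/N$, the points $\xi_N(U^lx)$, $0\leq l<N$, exhaust $\frac1N\Z/\Z$. Since $U\in[\cK]$, it follows that $\E(\phi_N\mid p)\to|J|$ in $\rL^1$. In particular, the law of $\xi_N$ tends to Lebesgue measure. Hence $\|\phi_N\circ g-\phi_N\|_1\to0$ for all $g\in[\cR]$.

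For $E\subset X$ and $\al\in[\cK]$, we deduce that $\E((1_E-1_E\circ\al)\phi_N\mid p)\to0$. Taking convex combinations over $\al$ gives
$$\E(1_E\,\phi_N\mid p)\to|J|\;\E(1_E\mid p)\quad\text{in }\rL^1\;.$$
View $\xi_N$ as taking values in $[0,1)$ and put $j_N=\lfloor n\xi_N\rfloor$. By the above, the measure of the set in the statement, with $j_N$ in place of $j$, tends to $0$. Also, the conditional distribution of $j_N$ given $(p,\pi)$ tends to the uniform one, in expected total variation. As the $\mu_z$ are nonatomic, we can make it exactly uniform by changing $j_N$ on a set whose measure tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.fibration}]
(1) We may assume that $\cR$ is of type III. Take a fibration from Lemma \ref{lem.exists}. By \eqref{eq.fiber}, the cocycle $m=\delta_\nu-\bar\delta$ compares the sizes of the fibers. We will subdivide the fibers so that all sizes become equal.

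Write $\cH$ as an increasing union of finite relations $\cH_k$, with $\cH_0$ trivial. Choose functions $u_k$ on $Z$, with $u_0=0$, such that $m=\partial u_k$ on $\cH_k$. Then $v_k=u_k-u_{k-1}$ is $\cH_{k-1}$-invariant and $m=\sum_k\partial v_k$. By successively adding an $\cH_k$-invariant function to $u_k$, we may assume that $e^{v_k}\geq2^k$. Put
$$n_k=\lfloor e^{v_k}\rfloor\qquad\text{and}\qquad b=\prod_kn_ke^{-v_k}\in(0,1]\;.$$
Restrict $\cR$ and $p$ to a set $X_0$ with $\mu_z(X_0)=b(z)$. This does not change the isomorphism class of $\cR$, which is of type III, and it adds $\partial\log b$ to $m$. So we may assume that
\begin{equation}\label{eq.modulus}
m=\sum_k\partial\log n_k\;,\qquad\text{where $n_k$ is $\cH_{k-1}$-invariant.}
\end{equation}

Let $\widetilde Z=\{(z,l_1,l_2,\ldots)\mid z\in Z,\ l_k\in[n_k(z)]\}$. Give it the measure $\tilde\nu$ under which $z$ has law $\nu$ and the $l_k$ are conditionally independent and uniform. Let $\widetilde\cH_k$ be the finite relation in which two points are equivalent if their $Z$-coordinates are $\cH_k$-equivalent and their coordinates $l_i$ agree for all $i>k$. Put $\widetilde\cH=\bigcup_k\widetilde\cH_k$. By \eqref{eq.modulus}, $\delta_{\tilde\nu}=\delta_\nu-m=\bar\delta$. So it suffices to lift $p$ to a fibration $\tilde p=(p,j_1,j_2,\ldots)$ over $\widetilde Z$.

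Fix a group $\{g_1,g_2,\ldots\}$ generating $\cR$ and a dense sequence $(f_i)$ in $\rL^2(X)$. Suppose that $p_k=(p,j_1,\ldots,j_k)$ has been defined, and let $\cK_k\subset\cK$ be its kernel. The $\cK_k$-invariant sets are exactly the $p_k$-measurable ones. So there is a convex combination $\Theta_k$ of the operators given by a finite set $F_k\subset[\cK_k]$ such that
$$\|\Theta_kf_i-\E(f_i\mid p_k)\|_2\leq2^{-k}\qquad\text{for all }i\leq k\;.$$
Define $j_{k+1}$ by Lemma \ref{lem.invariant}, with $\pi=(j_1,\ldots,j_k)$, $n=n_{k+1}\circ p$, $\eps=2^{-k}$ and $F=\{g_1,\ldots,g_k\}\cup F_1\cup\cdots\cup F_k$.

By construction, $\tilde p_*\mu=\tilde\nu$. By the Borel--Cantelli lemma, $\tilde p$ maps $\cR$ into $\widetilde\cH$. Its kernel is $\bigcap_k\cK_k$. Let $\phi$ be the indicator of a set that is invariant under this kernel. For $\al\in F_k$, we have $\phi\circ\al=\phi$ outside a set of measure $2^{1-k}$. So $\Theta_k\phi\to\phi$, and hence $\E(\phi\mid p_k)\to\phi$. Thus $\phi$ is $\tilde p$-measurable, which proves (1).

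(2) An invariant function for the Maharam extension of $\cR$ is $\cK$-invariant, so it is a function on $Z\times\R$. Since $p$ maps classes onto classes and $\bar\delta=\delta_\nu$, the two Maharam extensions have the same invariant functions. So the flows agree.

Let $\rho$ generate $\cH$, and let $\psi\in[[\cR]]$ be maximal among the elements that lie over $\rho$. By \eqref{eq.fiber}, $\mu_{\rho z}(X\setminus R(\psi))=\mu_z(X\setminus D(\psi))$. If $X\setminus D(\psi)$ were non-null, it would contain the domain of a non-null element of $[[\cR]]$ lying over $\rho$. By Hopf's lemma we could move the range of this element outside $R(\psi)$, contradicting maximality. So $\psi\in[\cR]$.

Take a treeing $\Phi\sqcup\{U_1,U_2,\ldots\}$ as in Lemma \ref{lem.kernel}. By density, some $\al\in[\langle\Phi\rangle]$ lies over $\rho$. Put $T_0=\al U_2$. By Lemma \ref{lem.ergodic}, $T_1=U_1\be$ is fiberwise ergodic for some $\be\in[\langle\Phi\rangle\cap\cK]$. If $\gamma\in[[\cR]]$ lies over $\rho^n$, then $T_0^{-n}\gamma\in[[\cK]]$ has the same domain and range as an element of $[[\langle T_1\rangle]]$. Hence $\langle T_0,T_1\rangle$ is dense. Applying Lemma \ref{lem.kernel}(1) to the treeing $\{T_0,T_1\}\sqcup(\Phi\cup\{U_3,U_4,\ldots\})$ gives an adapted basis.
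\end{proof}

\section{Relations of generic type are determined by their flow}\label{sec.unique}

We deduce the uniqueness statements of Theorem \ref{thm.A} from the following relative result.

\begin{theorem}\label{thm.relative}
Let $\cR$ on $(X,\mu)$ and $\cR'$ on $(X',\mu')$ be of generic type and infinite rank. Let $p$ and $p'$ be balanced fibrations over the same $(Z,\nu,\cH)$. Then there is a measure preserving isomorphism $\theta:X\to X'$ that carries $\cR$ onto $\cR'$ and satisfies $p'\circ\theta=p$.
\end{theorem}

Fix a generator $\rho$ of $\cH$. In the next three lemmas, $\cR$ is as in the theorem and $(T_i)_{i\geq0}$ is an adapted basis. By \eqref{eq.fiber}, each $T_i$ maps the measures $\mu_z$ to one another.

Call a map $\pi$ from $X$ to a finite set $V$ \emph{uniform} if its conditional distribution given $p$ is uniform. Then $\pi\circ T_i$ is uniform as well. For a measurable map $\si:Z\to\Sym(V)$, define the \emph{defect}
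$$\df(T_i,\pi,\si)=\mu\{x\mid\pi(T_ix)\neq\si(p(x))\,\pi(x)\}\;.$$
When the defects are small, we think of $V$ as a finite model of the basis. The first lemma refines a model, using (P). The second copies the refinement into the other relation, using (C). The third changes the basis there so that it fits the new model.

\begin{lemma}\label{lem.refine}
Let $\pi:X\to V$ be uniform, $E_1,\ldots,E_l\subset X$ measurable, $m\in\N$ and $\eta>0$. There are $r\in\N$, a map $f:X\to[r]$ and maps $\tau_i:Z\to\Sym(V\times[r])$ such that
\begin{itemize}
\item $(\pi,f)$ is uniform;
\item each of $E_1,\ldots,E_l$ is within $\eta$ of a $(p,\pi,f)$-measurable set;
\item $\df(T_i,(\pi,f),\tau_i)\leq\eta$ for all $i\leq m$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $(q_k)$ as in (P). Replacing $q_k$ by $(q_k,\pi)$, we may assume that $\pi$ is a function of $q_k$. Below, $i\leq m$, and \emph{mostly} means outside a set whose measure tends to $0$ as $k\to\infty$.

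We first cut the atoms of $q_k$ into pieces of nearly equal size. Let $s_k(x)$ be the $\mu_{p(x)}$-measure of the level set of $q_k$ that contains $x$. Then $s_k(T_ix)$ is the $\mu_{p(x)}$-measure of the level set of $q_k\circ T_i$ that contains $x$. The proof of \eqref{eq.ratio}, now conditioning on $p$ as well, shows that $s_k\circ T_i/s_k\to1$ in measure. Apply Lemma \ref{lem.round} to $\log s_k$, with a mesh that tends to $0$ slowly enough. We get functions $\bar s_k$ of $(p,q_k)$ such that $\bar s_k/s_k\to1$ uniformly and $\bar s_k\circ T_i=\bar s_k$ mostly.

Choose $N_k=|V|\,r_k$ so large that $N_k\bar s_k\geq k$ mostly, and put $n_k=\lceil N_k\bar s_k\rceil$. Lemma \ref{lem.invariant} gives functions $j_k$, conditionally uniform on $[n_k]$ given $(p,q_k)$, with $j_k\circ T_i=j_k$ mostly. Put $Q_k=(q_k,j_k)$. Then $Q_k\circ T_i$ mostly equals a function of $Q_k$. Call an atom of $Q_k$ in a fiber \emph{good} if $N_k\bar s_k\geq k$ on it. The good atoms mostly cover $X$, and they have fiber measure $(1+o(1))/N_k$, uniformly.

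In every fiber, each set $\pi^{-1}(v)$ has measure $r_k/N_k$ and is a union of atoms of $Q_k$. Give distinct labels from $[r_k]$ to as many of its good atoms as possible. Either all its good atoms receive a label, or $r_k$ of them do. So the labelled atoms still mostly cover $X$. Trim each of them to measure at most $1/N_k$. Then distribute the rest of $\pi^{-1}(v)$ among the labels, so that each label has measure exactly $1/N_k$. This defines $f_k:X\to[r_k]$ such that $\pi_k=(\pi,f_k)$ is uniform. Moreover, each of $(p,\pi_k)$ and $(p,Q_k)$ mostly equals a function of the other.

The second assertion now holds for large $k$. Also, there are maps $\tau_i(z)$ from $V\times[r_k]$ to itself such that $\pi_k(T_ix)=\tau_i(p(x))\pi_k(x)$ mostly. Since $\pi_k\circ T_i$ is uniform, the proportion of points outside the image of $\tau_i(z)$ is at most the $\mu_z$-measure of the exceptional set. Changing $\tau_i(z)$ on that proportion of its domain makes it a permutation. Take $f=f_k$ with $k$ large.
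\end{proof}

\begin{lemma}\label{lem.lift}
Let $\pi:X\to V$ be uniform, $c_0,\ldots,c_m:Z\times V\to\Sym([r])$ measurable and $\eta>0$. There is a map $f:X\to[r]$ such that $(\pi,f)$ is uniform and
$$\mu\{x\mid f(T_ix)\neq c_i(p(x),\pi(x))f(x)\}\leq\eta\qquad\text{for all }i\leq m\;.$$
\end{lemma}
\begin{proof}
Since $(T_i)$ is a basis, there is a cocycle $c:\cR\to\Sym([r])$ with $c(T_ix,x)=c_i(p(x),\pi(x))$ for all $i\leq m$. By (C), take $u:X\to\Sym([r])$ such that $u(T_ix)=c(T_ix,x)u(x)$ outside a set of measure $\eta/2$, for all $i\leq m$. By Lemma \ref{lem.invariant}, take $j:X\to[r]$, conditionally uniform given $(p,\pi,u)$, with $\mu\{j\circ T_i\neq j\}\leq\eta/2$ for all $i\leq m$. Put $f(x)=u(x)j(x)$.
\end{proof}

\begin{lemma}\label{lem.correct}
Let $\pi:X\to V$ be uniform, $m\geq2$, $\tau_0,\ldots,\tau_m:Z\to\Sym(V)$ measurable and $\eta>0$. There is an adapted basis $(S_i)_{i\geq0}$ of $\cR$ such that, for all $i\leq m$,
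$$\df(S_i,\pi,\tau_i)\leq\eta\qquad\text{and}\qquad d(S_i,T_i)\leq\df(T_i,\pi,\tau_i)+\eta\;.$$
\end{lemma}
\begin{proof}
The maps $\pi\circ T_i$ and $x\mapsto\tau_i(p(x))\pi(x)$ are both uniform. So they have the same distribution, in every fiber, on the set $N_i$ where they differ. Let $R\in[\cK]$ be fiberwise ergodic. By Hopf's lemma, there is an $\al_i\in[\langle R\rangle]$, supported in $N_i$, with $\df(T_i\al_i,\pi,\tau_i)=0$.

Use this first with $R=T_1$, for all $i\leq m$ other than $1$. Put $S_i=T_i\al_i$ if $i\leq m$ and $i\neq1,2$, and put $S_i=T_i$ if $i>m$. By Lemma \ref{lem.ergodic}, choose $\be_2\in[\langle T_1\rangle]$ with $d(\be_2,\id)\leq\eta$ such that $S_2=T_2\al_2\be_2$ is fiberwise ergodic. So far we have only slid along $T_1$, so $(S_0,T_1,S_2,S_3,\ldots)$ is a basis.

Now use $R=S_2$ to define $\al_1$. By Lemma \ref{lem.ergodic}, choose $\be_1\in[\langle S_2\rangle]$ with $d(\be_1,\id)\leq\eta$ such that $S_1=T_1\al_1\be_1$ is fiberwise ergodic. This is a slide along $S_2$. Hence $(S_i)$ is an adapted basis, and it satisfies the required estimates.
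\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.relative}]
Fix a group $\{g_1,g_2,\ldots\}$ generating $\cR$ and a dense sequence $(E_l)$ in the measure algebra of $X$. Do the same for $\cR'$. We construct by induction
\begin{itemize}
\item adapted bases $(T^k_i)_i$ of $\cR$ and $(T'^k_i)_i$ of $\cR'$,
\item finite sets $V_k$ and uniform maps $\pi_k:X\to V_k$ and $\pi'_k:X'\to V_k$,
\item numbers $m_k\in\N$ and $\eta_k>0$, and maps $\si^k_i:Z\to\Sym(V_k)$ for $i\leq m_k$.
\end{itemize}
The set $V_{k+1}$ will be the product of $V_k$ with a finite set, and $\pi_k$, $\pi'_k$ will be the first coordinates of $\pi_{k+1}$, $\pi'_{k+1}$. For all $i\leq m_k$, we will have
\begin{align}
\df(T^k_i,\pi_k,\si^k_i)&\leq\eta_k\;, & \df(T'^k_i,\pi'_k,\si^k_i)&\leq\eta_k\;,\label{eq.def}\\
d(T^{k+1}_i,T^k_i)&\leq4\eta_k\;, & d(T'^{k+1}_i,T'^k_i)&\leq4\eta_k\;.\label{eq.cauchy}
\end{align}
Start with the bases given by Theorem \ref{thm.fibration}, a one point set $V_0$, $m_0=2$ and $\eta_0=1$. We describe the step from $k$ to $k+1$ for even $k$. For odd $k$, the roles of $\cR$ and $\cR'$ are exchanged.

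Put $T^{k+1}_i=T^k_i$. Outside a set of small measure, each of $g_1,\ldots,g_k$ is given piecewise by finitely many words in this basis. So we can choose $m=m_{k+1}>m_k$ and $\eta=\eta_{k+1}\leq\eta_k/2$ with the following property.
\begin{itemize}
\item[$(*)$] If $S_i\in T^k_i[\cK]$ and $d(S_i,T^k_i)\leq8\eta$ for all $i\leq m$, then $(g_lx,x)\in\langle S_0,\ldots,S_m\rangle$ for all $l\leq k$ and all $x$ outside a set of measure $2^{-k}$.
\end{itemize}
Apply Lemma \ref{lem.refine} to $\pi_k$ and $E_1,\ldots,E_k$. We get $V_{k+1}=V_k\times[r]$, $\pi_{k+1}=(\pi_k,f)$ and $\si^{k+1}_i=\tau_i$, with defects at most $\eta$.

Let $i\leq m_k$. If $x$ lies outside the defect sets of $T^k_i$ for both $\pi_k$ and $\pi_{k+1}$, then the first coordinate of $\tau_i(p(x))\pi_{k+1}(x)$ is $\si^k_i(p(x))\pi_k(x)$. Give $Z\times V_{k+1}$ the product of $\nu$ and the uniform measure, which is the law of $(p,\pi_{k+1})$. Outside a subset of measure $\eta_k+\eta$, the first coordinate of $\tau_i(z)(v,l)$ thus equals $\si^k_i(z)v$. Completing partial bijections of $[r]$ to permutations, we find $c_i:Z\times V_k\to\Sym([r])$ such that
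$$\tau_i(z)(v,l)=\bigl(\si^k_i(z)v,\;c_i(z,v)\,l\bigr)$$
outside that subset.

Apply Lemma \ref{lem.lift} to $\cR'$, $\pi'_k$ and these $c_i$. We get a uniform map $\pi'_{k+1}=(\pi'_k,f')$. Since $(p',\pi'_{k+1})$ has the same law as $(p,\pi_{k+1})$, we have
$$\df(T'^k_i,\pi'_{k+1},\tau_i)\leq2(\eta_k+\eta)\qquad\text{for all }i\leq m_k\;.$$
Finally, apply Lemma \ref{lem.correct} to $\pi'_{k+1}$ and $\tau_0,\ldots,\tau_m$. We get an adapted basis $(T'^{k+1}_i)$ whose defects are at most $\eta$ for all $i\leq m$. For $i\leq m_k$, we have $d(T'^{k+1}_i,T'^k_i)\leq2\eta_k+3\eta\leq4\eta_k$. This completes the induction.

All $T^k_i$ belong to the coset $T^0_i[\cK]$, which is complete for $d$. By \eqref{eq.cauchy}, they converge to some $T^\infty_i$ in that coset, and $d(T^\infty_i,T^k_i)\leq8\eta_k$ for $i\leq m_k$. For even $k$ we have $T^k_i=T^{k+1}_i$, so that $(*)$ applies to $S_i=T^\infty_i$. Hence the $T^\infty_i$ generate $\cR$. The odd steps show in the same way that the limits $T'^\infty_i$ generate $\cR'$.

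Let $V_\infty$ be the inverse limit of the $V_k$, with the uniform measure. The map $(p,(\pi_k)_k):X\to Z\times V_\infty$ is measure preserving, and every $E_l$ is measurable with respect to it. So it is an isomorphism, and the same holds for $X'$. We get a measure preserving isomorphism $\theta:X\to X'$ with $p'\circ\theta=p$ and $\pi'_k\circ\theta=\pi_k$ for all $k$.

By \eqref{eq.def}, both $T^\infty_i$ and $\theta^{-1}T'^\infty_i\theta$ have defect at most $9\eta_k$ with respect to $\pi_k$ and $\si^k_i$, once $m_k\geq i$. So for $l\leq k$, their compositions with $\pi_l$ agree outside a set of measure $18\eta_k$. Letting $k\to\infty$, these compositions agree almost everywhere. The compositions with $p$ agree as well. Hence $\theta T^\infty_i\theta^{-1}=T'^\infty_i$ for all $i$, and $\theta$ carries $\cR$ onto $\cR'$.
\end{proof}

\section{Every flow occurs, and the fundamental group is $\R_+$}\label{sec.models}

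Recall the relations $\cR_\rho$ defined by \eqref{eq.model}. The space $Z$ is either nonatomic or a single point.

\begin{proposition}\label{prop.model}
The relation $\cR_\rho$ is of generic type and infinite rank. It has the same associated flow as $\rho$.
\end{proposition}
\begin{proof}
Finitely generated free groups are residually finite, so $\F_\infty\to K$ is injective. Hence the action is free and $\cR_\rho$ is treeable. Let $\Gamma$ be the kernel of the homomorphism $\F_\infty\to\Z$ that sends every $a_i$ to $1$. Since $a_j\to e$ in $K$, we have $a_ia_j^{-1}\to a_i$ as $j\to\infty$. So $\Gamma$ is dense in $K$. It follows that the projection onto $Z$ is a balanced fibration. In particular, $\cR_\rho$ is ergodic and has the same flow as $\rho$.

The non-amenable group $\Gamma$ acts freely and preserves a probability measure, so $\cR_\rho$ is non-amenable. If $\rho$ preserves a $\sigma$-finite measure, apply Remark \ref{rem.cost} with $T=a_1$ and $Y=Z_0\times K$, where $Z_0$ has finite measure. So $\cR_\rho$ has infinite rank in all cases.

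Property (P) follows by taking products of the partitions given by (P) for $\langle\rho\rangle$ with the partitions given by the finite quotients of $K$.

To prove (C), let $c:\cR_\rho\to L$ be a cocycle into a finite group, $m\in\N$ and $\eps>0$. Choose a finite quotient $K\to Q$, written $k\mapsto\bar k$, a finitely valued map $q:Z\to W$ and a permutation $\bar\rho$ of $W$. Put $\Sigma=W\times Q$ and $\omega(z,k)=(q(z),\bar k)$. We can make these choices, and find maps $c_i:\Sigma\to L$, such that
$$q(\rho z)=\bar\rho\,q(z)\qquad\text{and}\qquad c(a_ix,x)=c_i(\omega(x))\quad\text{for all }i\leq m\;,$$
for all $x=(z,k)$ outside a set of measure $\eps$.

Let $a_i$, $i\leq m$, act on $\Sigma$ by $a_i(w,s)=(\bar\rho w,\bar a_is)$, and on $\Sigma\times L$ by $a_i(\omega,l)=(a_i\omega,c_i(\omega)l)$. Let the other generators act trivially. Both actions extend continuously to $K$. Define $u:Z\times K\to L$ by
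$$(\omega(x),u(x))=k\cdot\bigl(k^{-1}\cdot\omega(x),e\bigr)\qquad\text{for }x=(z,k)\;.$$
Outside the exceptional set, $\omega(a_ix)=a_i\omega(x)$, so that $(a_ik)^{-1}\omega(a_ix)=k^{-1}\omega(x)$. Therefore $u(a_ix)=c(a_ix,x)u(x)$ there, for all $i\leq m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
The existence statements follow from Proposition \ref{prop.model} and Krieger's theorem. Uniqueness in (2) is Theorem \ref{thm.relative} with $Z$ a point. In (1), the implications (a) $\Rightarrow$ (b) $\Rightarrow$ (c) are immediate.

Suppose we are given a conjugacy of the associated flows. By Theorem \ref{thm.fibration}, $\cR$ and $\cR'$ have balanced fibrations over ergodic hyperfinite relations $\cH$ and $\cH'$ with these flows. By Krieger's theorem, the conjugacy is induced by an isomorphism of $\cH$ with $\cH'$, which we use to identify them. Multiply $\mu'$ by $(d\nu/d\nu')\circ p'$. The fibration $p'$ remains balanced, and now $\nu'=\nu$. Theorem \ref{thm.relative} gives an isomorphism of $\cR$ with $\cR'$ over $Z$, and it induces the given conjugacy.
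\end{proof}

Denote by $\cR_*$ the II$_1$ relation $\cR(\F_\infty\acts K)$, and by $\cR_*^\infty$ its infinite amplification. Restricting to a set of finite measure and using Theorem \ref{thm.A}(2), we see that $\cR_*^\infty$ is the only II$_\infty$ relation of generic type and infinite rank.

\begin{proof}[Proof of Theorem \ref{thm.C}]
Let $\rho$ be of type III, with Maharam extension $\tilde\rho$. The ergodic components $\rho_\omega$, $\omega\in\Omega$, of $\tilde\rho$ are of type II$_\infty$. The Maharam extension of $\cR_\rho$ is given by \eqref{eq.model} with $\tilde\rho$ in place of $\rho$. So its ergodic components are the relations $\cR_{\rho_\omega}$. By Proposition \ref{prop.model}, they are all isomorphic with $\cR_*^\infty$.

The continuous core of $\rL(\cR_\rho)$ is therefore a direct integral over $\Omega$ of factors isomorphic with $M\ovt\B(\ell^2(\N))$. Hence it is isomorphic with $\rL^\infty(\Omega)\ovt M\ovt\B(\ell^2(\N))$. By Theorem \ref{thm.A}, this proves (2).

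Now take $\rho$ of type III$_1$. The Maharam extension of $\cR_\rho$ is then itself isomorphic with $\cR_*^\infty$. Translation in the real variable is a continuous flow of automorphisms of this relation that scales the measure. This proves (1).
\end{proof}

\section{Generic actions of $\F_n$}\label{sec.generic}

Let $\G$ be the group of all nonsingular automorphisms of $(X,\mu)$, or the group of those that preserve a given infinite $\sigma$-finite measure $\lambda\sim\mu$, or the group of those that preserve $\mu$. In the first and third cases, put $\lambda=\mu$. The weak topology on $\G$ is given by strong convergence of the associated unitaries on $\rL^2(X,\lambda)$. It makes $\G$ a Polish group, and the space of actions of $\F_n$ is $\G^n$. We need two classical facts.

First, the generic element of $\G$ is ergodic, of type III$_1$, II$_\infty$ and II$_1$ respectively \cite{CHP,Sa,Hal}.

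Second, if $\cH$ is the orbit relation of such an element, then $[\cH]$ is dense in $\G$. Indeed, given $g\in\G$, take a fine countable partition on whose atoms $P$ the derivative of $g$ is nearly constant. Each $P$ can be mapped onto $gP$ by an element of $[[\cH]]$ with nearly constant derivative. This follows from Hopf's lemma in type II, and by exhaustion from the fact that the ratio set is full in type III$_1$.

\begin{proposition}\label{prop.generic}
For $2\leq n\leq\infty$, the generic element of $\G^n$ is a free action whose orbit equivalence relation is of generic type.
\end{proposition}
\begin{proof}
Generic ergodicity follows from the first fact. Note that $T\mapsto\mu(A\cap T^{-1}B)$ is continuous on $\G$ for all measurable $A$ and $B$.

Fix finitely many generators, finitely many measurable sets and $\eps>0$. Consider the actions for which there is a finitely valued map $q$ that satisfies both conditions of (P) with error less than $\eps$, for these sets and for these generators and their inverses. They form an open set. It contains $[\cH]^n$, so it is dense. A countable intersection of such sets shows that (P) is generic.

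For freeness and (C), we use the following observation. Let $(\cP_k)$ be an increasing generating sequence of countable partitions of $X$ into sets of finite $\lambda$-measure. Let $T=(T_i)\in\G^n$. Let $\widetilde T$ be a skew product extension of $T$ to $X\times Y$, by measure preserving transformations of a standard probability space $Y$. Choose measure preserving isomorphisms $\theta_k:(X,\lambda)\to(X,\lambda)\times Y$ with $\theta_k(P)=P\times Y$ for all $P\in\cP_k$. The unitaries associated with $\theta_k^{-1}\widetilde T_i\theta_k$ and with $T_i$ have the same matrix coefficients on $\cP_k$-measurable vectors. So $\theta_k^{-1}\widetilde T\theta_k\to T$.

For a non-trivial word $w$, the set of actions in which the fixed point set of $w$ has measure less than $\eps$ is open. Indeed, this condition holds if and only if $\mu\{q\circ w=q\}<\eps$ for some finitely valued $q$. The set is dense, by the observation applied to the product with a free p.m.p.\ action. So freeness is generic.

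Finally, fix a finite group $L$, a finite $m\leq n$, a number $\eps>0$ and maps $c_1,\ldots,c_m:X\to L$ that are $\cP_l$-measurable for some $l$. Consider the set of $T$ for which some $u:X\to L$ satisfies
$$\mu\{x\mid u(T_ix)\neq c_i(x)u(x)\}<\eps\qquad\text{for all }i\leq m\;.$$
It is open. To see that it is dense, take $Y=L$ and $\widetilde T_i(x,y)=(T_ix,c_i(x)y)$, with $c_i=e$ for $i>m$. For $k\geq l$, the second coordinate of $\theta_k$ solves the equations exactly for $\theta_k^{-1}\widetilde T\theta_k$. Now let $(c_1,\ldots,c_m)$ run through a countable family that is dense for convergence in measure. It follows that (C) is generic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Take an action as in Proposition \ref{prop.generic} whose generators are all ergodic, of the type given by the first fact. These actions form a comeager set. Let $\cR$ be the orbit equivalence relation. We check that it has infinite rank.

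In case (1), the Maharam extension of $T_1$ is already ergodic, so $\cR$ is of type III$_1$. A free ergodic action of a free product is non-amenable as soon as both free factors act recurrently \cite[Corollary F]{HV}. So $\cR$ is non-amenable. In case (2), $\cR$ is of type II$_\infty$, and it has infinite rank by Remark \ref{rem.cost}. In case (3), it is of type II$_1$ and has infinite cost.

By Theorem \ref{thm.A}, $\cR$ is isomorphic with $\cR_\rho$ for $\rho$ of type III$_1$ in case (1), with $\cR_*^\infty$ in case (2), and with $\cR_*$ in case (3). We saw in the proof of Theorem \ref{thm.C} that $\cR_*^\infty$ is the Maharam extension of this $\cR_\rho$.
\end{proof}

\end{document}
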